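\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{mathrsfs}

\def\N{\mathbb{N}}
\def\Set{\mathbf{Set}}
\def\D{\mathscr{D}}
\def\<{\langle}
\def\>{\rangle}
\def\void{\varnothing}
\def\K{\mathsf{K}}
\def\Pos{\mathrm{Pos}}
\def\dom{\mathrm{dom}}
\def\End{\mathrm{end}}
\def\ask{\mathrm{ask}}
\def\bit{\mathrm{bit}}
\def\Arg{\mathrm{arg}}
\def\ans{\mathrm{ans}}
\def\call{\mathrm{call}}
\def\cell{\mathrm{cell}}
\def\rl#1{\mathsf{#1}}
\let\phi=\varphi

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}
\title[The propositional logic of Kleene realizability]
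  {The propositional logic of Kleene realizability\\
  is not recursively axiomatizable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that the propositional logic of Kleene realizability is
  $\Pi^0_3$-hard, and thus neither decidable nor recursively
  axiomatizable.
\end{abstract}
\maketitle

\section{Introduction}

Miquel~\cite{Miq20b} proved that every $\Set$-based tripos is induced
by an implicative algebra~\cite{Miq20a}.
Validity in such a tripos is therefore always a form of uniform
realizability: a propositional formula is valid when the meet of its
values under all valuations lies in the separator.
The basic example is the effective tripos~\cite{HJP80}, which is built
from Kleene's realizability~\cite{Kle45}.
Here every theorem of intuitionistic propositional logic is
realizable~\cite{Nel47}, and Rose~\cite{Ros53} showed in 1953 that the
converse fails.
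Many other realizable formulas have been found since then; see the
survey~\cite{Pli09}.
For \emph{predicate} formulas, Plisko~\cite{Pli77} proved that
realizability is not arithmetical.
For propositional formulas it has remained open, as far as we know,
whether realizability is decidable, and whether it can be axiomatized
at all.

We answer both questions in the negative.
The literature has several definitions of a realizable propositional
formula, ranging from \emph{absolute realizability} to
\emph{irrefutability} (Definition~\ref{d:Real}), and the result holds
for all of them:
\begin{theorem}\label{th:Main}
  Let $L$ be a set of irrefutable propositional formulas that contains
  all absolutely realizable formulas.
  Then every $\Pi^0_3$ set is many-one reducible to~$L$.
  In particular, neither $L$ nor its complement is recursively
  enumerable.
\end{theorem}

The proof has a point of resemblance with~\cite{Miq20b}.
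There, a circular definition is avoided by forming atoms
$s\mapsto\alpha$ whose left-hand side is a set of \emph{codes}, and by
giving these atoms a meaning afterwards through a conversion function.
Our realizer faces a circularity too.
It must call its hypotheses on functions whose correctness depends on
truth values that it cannot inspect, and on the results of these very
calls.
We let it compute with atoms made of codes, and we use a conversion
function only to verify it.

Three ingredients have a history.
Parallel evaluation underlies the examples of Rose and Tseitin
(see~\cite{Pli09}).
Programs that change their behavior once a functional has returned a
value on them come from the continuity theorems for effective
operations~\cite{KLS59}.
Finally, encoding machines by dominoes is due to Wang~\cite{Wan61},
and the idea of obtaining the grid by combining horizontal and
vertical pieces of information was suggested by the recent tiling
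proof of the undecidability of Medvedev's logic~\cite{AK26}.
(That logic is different from the ones considered here, since its
complement is recursively enumerable.)

We begin with the definitions concerning realizability and dominoes.

\subsection{Realizable formulas}
We reason classically, and we use the following notation:
\begin{itemize}
\item $\<x,y\>$ is a computable bijection from $\N^2$ to~$\N$;
\item $\iota_j(x):=\<j,x\>$, and $j$ is called the \emph{tag} of this
  number;
\item $e\cdot x$ is the value at~$x$ of the $e$-th partial computable
  function. Application associates to the left, and any assertion
  about $e\cdot x$ includes that it is defined;
\item $\K x$ is an index, computed from~$x$, of the constant function
  with value~$x$;
\item $W_e$ is the $e$-th recursively enumerable (r.e.) set, and
  $W_{e,s}$ is the part of it that is enumerated in $s$ steps.
\end{itemize}

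A \emph{valuation} $\rho$ assigns a subset of~$\N$ to each
propositional variable.
It extends to all formulas by $\rho(\bot):=\void$ and
$$\begin{array}{r@{~~}c@{~~}l}
  \rho(A\land B)&:=&\{\<x,y\>:x\in\rho(A),~y\in\rho(B)\}\\[3pt]
  \rho(A\lor B)&:=&\{\iota_0(x):x\in\rho(A)\}\cup
    \{\iota_1(y):y\in\rho(B)\}\\[3pt]
  \rho(A\to B)&:=&\{e:e\cdot x\in\rho(B)~\text{for all}~x\in\rho(A)\}.
\end{array}$$
We let $\lnot A:=A\to\bot$, so that $\rho(\lnot A)$ is $\N$ if
$\rho(A)=\void$, and is empty otherwise.
The realizers of an arithmetical sentence~\cite{Kle45} obey the same
clauses.
Moreover, $\<n,y\>$ realizes $\exists x\,\theta(x)$ when $y$ realizes
$\theta(n)$, and $e$ realizes $\forall x\,\theta(x)$ when $e\cdot n$
realizes $\theta(n)$ for all~$n$.

\begin{definition}\label{d:Real}
  A propositional formula~$A$ is:
  \begin{enumerate}
  \item \emph{absolutely realizable} if some number belongs to
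    $\rho(A)$ for all valuations~$\rho$;
  \item \emph{irrefutable} if, whenever arithmetical formulas
    (possibly with free variables) are substituted for its variables,
    the universal closure of the result has a realizer.
  \end{enumerate}
\end{definition}

\begin{remarks}
  (1)~Absolute realizability is validity in the effective tripos, and
  it implies irrefutability.
  Between the two lie \emph{uniform} realizability (one number
  realizes all closed arithmetical instances) and \emph{effective}
  realizability (a realizer can be computed from the instance).\par
  (2)~For a finite set~$J$, identified with a set of numbers, we take
  $\rho(\bigvee_{j\in J}A_j)$ to be
  $\{\iota_j(x):j\in J,~x\in\rho(A_j)\}$.
  This agrees with iterated binary disjunction up to computable
  translations that do not depend on~$\rho$.
  Such translations lift through all connectives, so the convention
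  does not affect Definition~\ref{d:Real}.\par
  (3)~When a valuation~$\rho$ is fixed, we write $A$ for $\rho(A)$.
\end{remarks}

To refute a formula, we shall use the following criterion:
\begin{lemma}\label{l:Criterion}
  Let $(\rho_m)_{m\in\N}$ be valuations such that, for each
  variable~$p$, the relation $x\in\rho_m(p)$ is arithmetical in
  $(x,m)$.
  If $A$ is irrefutable, then there is a total computable
  function~$f$ such that $f(m)\in\rho_m(A)$ for all~$m$.
\end{lemma}

\begin{proof}
  Define the relation $x\in\rho_m(p)$ by a formula $\theta_p(x,m)$
  without $\lor$ and~$\exists$.
  A sentence of this form has a realizer if and only if it is
  true~\cite[\S3.2]{Tro73}.
  Hence the realizers of $\exists x\,\lnot\lnot\theta_p(x,m)$ are the
  pairs $\<x,y\>$ with $x\in\rho_m(p)$ and $y\in\N$.
  This set and $\rho_m(p)$ are translated into each other by programs
  that do not depend on~$m$.
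  By induction, the same holds for $\rho_m(A)$ and the set of
  realizers of the corresponding instance $A'(m)$ of~$A$.
  We obtain $f(m)$ by applying a realizer of $\forall m\,A'(m)$ to~$m$
  and translating the result.
\end{proof}

\subsection{Domino systems with input}

\begin{definition}
  A \emph{domino system} is a tuple $\D=(D,H,V,D_*,D_0,D_1)$, where
  $D$ is a finite set, $H,V\subseteq D^2$, and
  $D_*,D_0,D_1\subseteq D$, with $D_*\cap D_0$ and $D_*\cap D_1$
  nonempty.
  A \emph{tiling} of~$\D$ is a pair of maps $X:\N\to\{0,1\}$ and
  $\tau:\N^2\to D$ such that for all $k,l\in\N$:
  $$\begin{array}{l@{\qquad}l}
    (\tau(k,l),\tau(k+1,l))\in H&\tau(0,l)\in D_*\\[3pt]
    (\tau(k,l),\tau(k,l+1))\in V&\tau(k,0)\in D_{X(k)}.
  \end{array}$$
  The tiling is \emph{computable} when both $X$ and $\tau$ are.
  A pair $(n,j)\in\N\times\{0,1\}$ is \emph{possible} if $X(n)=j$ for
  some tiling $(X,\tau)$.
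  A \emph{selector} is a map $g:\N\to\{0,1\}$ such that $(n,g(n))$ is
  possible for all~$n$.
\end{definition}

\begin{fact}\label{f:Impossible}
  The set of impossible pairs is r.e.
\end{fact}

\begin{proof}
  By K\"onig's lemma, $(n,j)$ is impossible if and only if the above
  constraints, together with $X(n)=j$, are already unsatisfiable on
  some finite square.
\end{proof}

\begin{proposition}\label{p:Dominoes}
  From $e\in\N$ one can compute a domino system $\D_e$ such that:
  \begin{enumerate}
  \item if $W_e$ is cofinite, then $\D_e$ has a computable tiling;
  \item if $W_e$ is not cofinite, then $\D_e$ has no computable
    selector.
  \end{enumerate}
\end{proposition}

\begin{proof}
  For $j\in\{0,1\}$, let $U_j$ be the set of all $\<x,n\>$ with
  $n\le x$ such that, for some~$s$, the computation of
  $n\cdot\<x,n\>$ returns $1-j$ within $s$ steps and
  $x\notin W_{e,s}$.
  The sets $U_0$ and $U_1$ are disjoint, and r.e.\ uniformly in~$e$.
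  Say that $X:\N\to\{0,1\}$ is \emph{good} if $X(k)=j$ whenever
  $k\in U_j$.

  From~$e$ we compute a deterministic Turing machine with a one-way
  infinite tape which, started on the tape~$X$, runs forever if $X$ is
  good, and enters a rejecting state otherwise.
  Let $\Gamma$ be the set of cell contents (a symbol, with or without
  a state), let $\#\notin\Gamma$ mark the left border, and let
  $\mathrm{next}(\alpha,\beta,\gamma)$ be the next content of a cell
  containing~$\beta$ whose neighbors contain $\alpha$ and~$\gamma$.
  (Its value is arbitrary on triples that occur in no run.)
  We define $\D_e$ as follows:
  \begin{itemize}
  \item $D$ is the set of
    $(\alpha,\beta,\gamma)\in(\Gamma\cup\{\#\})\times\Gamma^2$ such
    that $\beta$ does not carry the rejecting state;
  \item $H$ relates $(\alpha,\beta,\gamma)$ to
    $(\alpha',\beta',\gamma')$ when $\alpha'=\beta$ and
    $\beta'=\gamma$;
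  \item $V$ relates them when
    $\beta'=\mathrm{next}(\alpha,\beta,\gamma)$;
  \item $D_*$ is defined by $\alpha=\#$;
  \item $D_j$ requires $\beta$ to be the symbol~$j$, with the initial
    state if $\alpha=\#$, and with no state otherwise.
  \end{itemize}
  In any tiling $(X,\tau)$, the middle components of row~$l$ form the
  $l$-th configuration of the run on~$X$.
  So $X$ belongs to a tiling if and only if it is good, and then
  $\tau$ is computable from~$X$.

  (1)~If $W_e$ is cofinite, then $U_1$ is computable.
  Indeed, when $x\in W_e$ only finitely many~$s$ have to be examined,
  and there are finitely many pairs $\<x,n\>$ with $n\le x$ and
  $x\notin W_e$.
  The characteristic function of~$U_1$ is thus good and computable.

  (2)~Suppose that $W_e$ is not cofinite, and let $n$ be an index of a
  total function $g:\N\to\{0,1\}$.
  Pick $x\ge n$ outside~$W_e$, and let $k:=\<x,n\>$.
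  Then $k\in U_{1-g(k)}$, so that $(k,g(k))$ is impossible.
\end{proof}

\section{The formula of a domino system}

Until Section~\ref{ss:Conclusion}, $\D$ is a fixed domino system.

\subsection{Sorts and variables}
We use six \emph{sorts}: three \emph{horizontal} sorts $h_0,h_1,h_2$
and three \emph{vertical} sorts $v_0,v_1,v_2$.
The sorts $h_0$ and $v_0$ are \emph{initial}.
Each sort~$c$ has a successor $c^+\neq c$, given by
$$h_0^+=h_1,\qquad h_1^+=h_2,\qquad h_2^+=h_1,$$
and likewise for the vertical sorts.
We extend the notation to all $k\in\N$ by $h_{k+1}:=h_k^+$ and
$v_{k+1}:=v_k^+$.

We add to~$D$ a new tile~$\bullet$ that matches only itself, letting
$H^\bullet:=H\cup\{(\bullet,\bullet)\}$ and
$V^\bullet:=V\cup\{(\bullet,\bullet)\}$.
For $c$ horizontal, $d$ vertical and $j\in\{0,1\}$, the set
$D(c,d,j)$ consists of:
\begin{itemize}
\item the tiles $t\in D$ such that $t\in D_*$ if $c$ is initial, and
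  $t\in D_j$ if $d$ is initial;
\item the tile $\bullet$, unless both $c$ and $d$ are initial.
\end{itemize}
Note that this set is never empty.

The propositional variables are $z_0$, $z_1$, $q$, the variables
$b_c$, $a^0_c$, $a^1_c$ for each sort~$c$, and the variables
$p^t_{c,d}$ for $c$ horizontal, $d$ vertical and
$t\in D\cup\{\bullet\}$.

\subsection{Defining the formula $\Phi_{\D}$}
We write $B_h$ and $B_v$ for the disjunctions of the variables $b_c$
over the horizontal and over the vertical sorts, and we let
$$\begin{array}{r@{~~}c@{~~}l@{\qquad\qquad}r@{~~}c@{~~}l}
  A_c&:=&a^0_c\lor a^1_c&
  R_c&:=&\lnot b_c\lor\lnot b_{c^+}\\[3pt]
  G&:=&\bigvee_c(b_c\to q)&
  O_c&:=&\lnot b_c\lor(b_{c^+}\to q)
\end{array}$$
$$\Diamond C~:=~(\lnot\lnot z_0\to C)\lor(\lnot\lnot z_1\to C)
\eqno(\text{for each formula}~C)$$
Let $\Theta$ be the conjunction of the following \emph{hypotheses}:
$$\begin{array}{l@{\quad}l@{\quad}l}
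  \text{(Excl)}&\lnot(z_0\land z_1)\quad\text{and}\quad
    \lnot(b_c\land b_{c'})&(c\neq c')\\[4pt]
  \text{(Side)}&\lnot\lnot(z_0\lor z_1)\to
    \lnot z_0\lor\lnot z_1\\[4pt]
  \text{(Sort)}&\lnot\lnot\bigvee_c b_c\to\bigvee_c\lnot b_c\\[4pt]
  \text{(Step)}&(A_c\to R_c)\to O_c\\[4pt]
  \text{(Tile)}&(\lnot B_v\to a^j_c)\to(\lnot B_h\to A_d)\to
    \bigvee_{t\in D(c,d,j)}p^t_{c,d}&(j\in\{0,1\})\\[4pt]
  \text{(Hor)}&p^t_{c,d}\to p^{t'}_{c^+,d}\to
    \lnot b_{c^+}\lor\lnot b_d&((t,t')\notin H^\bullet)\\[4pt]
  \text{(Ver)}&p^t_{c,d}\to p^{t'}_{c,d^+}\to
    \lnot b_c\lor\lnot b_{d^+}&((t,t')\notin V^\bullet)\\[4pt]
  \text{(First)}&(A_{h_0}\to\Diamond R_{h_0})\to\Diamond O_{h_0}\\[4pt]
  \text{(Next)}&(\lnot b_{c^{++}}\to A_c)\to
    (A_{c^+}\to\Diamond R_{c^+})\to\Diamond O_{c^+}
\end{array}$$
In (Excl) and (Step), $c$ and $c'$ range over all sorts.
From (Tile) onwards, $c$ is horizontal and $d$ is vertical.
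Finally we let
$$\Phi_{\D}~:=~\Theta\to\Diamond G.$$
This formula is computable from~$\D$.

\begin{remark}
  The following picture may help.
  A position on one of the two axes of~$\N^2$ may be hidden, and $b_c$
  says that it has sort~$c$.
  An element of~$A_c$ is an edge from a position of sort~$c$ to the
  next position.
  It is a realizer when the hidden position is one of its ends, or
  lies on the other axis, or does not exist.
  Then (Step) says that each position begins an edge, while (Tile),
  (Hor) and (Ver) tile the pairs of edges.
  The hypotheses (First) and (Next) are variants of (Step) in which a
  bit~$i$ must be announced at once, the rest of the answer being due
  only if $z_i$ holds.
  These bits will yield a computable selector, unless one of them can
  be used to realize~$\Diamond G$.
\end{remark}

\section{Extracting the realizer}
\label{s:Realizer}

In this section, we prove that $\Phi_{\D}$ is absolutely realizable
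when $\D$ has no computable selector.

We fix a valuation and a number $r\in\Theta$.
The components of~$r$ are written $\rl{side}$, $\rl{sort}$,
$\rl{step}_c$, $\rl{tile}_{c,d,j}$, $\rl{hor}$, $\rl{ver}$,
$\rl{first}$ and $\rl{next}_c$, the indices of $\rl{hor}$ and
$\rl{ver}$ being clear from the context.
By (Excl), at most one of the sets $z_0,z_1$ and at most one of the
sets $b_c$ is nonempty.
All the programs below are computed from~$r$ alone; the valuation is
used only to reason about them.

\subsection{Defining the atoms}
A \emph{code} is a pair $(c,x)$ formed by a sort and a number.
An \emph{atom} is an expression $s\mapsto c$, where $s$ is a finite
set of codes and $c$ is a sort.
Atoms are ordered by
$$(s\mapsto c)\le(s'\mapsto c')\qquad\text{iff}\qquad
s\subseteq s'~~\text{and}~~c=c'.$$
We say that $s$ is \emph{correct} when $x\in A_c$ for all
$(c,x)\in s$, and we convert atoms into truth values by
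$$\phi(s\mapsto c)~:=~\begin{cases}
  \lnot b_c&\text{if $s$ is correct}\\
  \N&\text{otherwise.}
\end{cases}$$
An atom~$\alpha$ is \emph{true} when $\phi(\alpha)=\N$.
Thus $s\mapsto c$ is false exactly when $s$ is correct and
$b_c\neq\void$, and every atom above a true atom is true.

For $c$ horizontal, $d$ vertical, $x=\iota_j(u)$ with $j\in\{0,1\}$,
and $y\in\N$, we write
$$\cell_{c,d}(x,y)~:=~\rl{tile}_{c,d,j}\cdot\K u\cdot\K y.$$
The following is immediate from (Tile):
\begin{fact}\label{f:Cell}
  Suppose that $x\in A_c$ or $B_v\neq\void$, and that $y\in A_d$ or
  $B_h\neq\void$.
  Then $\cell_{c,d}(x,y)=\iota_t(w)$ for some $t\in D(c,d,j)$ and
  $w\in p^t_{c,d}$.
\end{fact}

\subsection{Defining the programs}
\label{ss:Programs}
The four definitions below refer to one another, but only through
indices, which they run or pass as arguments.
They are therefore legitimate by the recursion theorem, with~$r$ as a
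parameter.
In particular, the indices $\Arg(n,\nu)$ and $\ans^i(N)$ are always
defined.

\subsubsection*{Bits}
Let $n\in\N$, and let $\nu=(x_0,\ldots,x_{k-1})$ be a sequence of
numbers.
For $k\le n$, we let
$$\ask(n,\nu)~:=~\begin{cases}
  \rl{first}\cdot\Arg(n,\nu)&\text{if}~k=0\\
  \rl{next}_{h_{k-1}}\cdot\K x_{k-1}\cdot\Arg(n,\nu)&\text{if}~k>0.
\end{cases}$$
We let $\bit(n,\nu)$ be the tag of $\ask(n,\nu)$ if $k\le n$, and the
tag of~$x_n$ if $k=n+1$.
In both cases, $\bit(n,\nu)$ is undefined unless this tag is $0$
or~$1$.

For $k\le n$, the program $\Arg(n,\nu)$ acts on an input~$x$ as
follows.
It computes $\bit(n,\nu)$ and $\bit(n,\nu x)$ in parallel, where
$\nu x$ is $\nu$ followed by~$x$.
It sets $j:=1-\bit(n,\nu)$ if the first computation finishes first,
and $j:=\bit(n,\nu x)$ if the second one does.
It then returns $\iota_j(w)$, where $w$ is an index of the function
that ignores its argument and computes $\ans^j(n,\nu)\cdot x$.

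\subsubsection*{Nodes}
There are two kinds of \emph{nodes}.
Each node~$N$ has an atom $\alpha_N$ and, for $i\in\{0,1\}$, a
possibly undefined value $\call^i(N)$.
\begin{itemize}
\item A \emph{free node} is an atom $N=(s\mapsto c)$.
  We let $\alpha_N:=N$ and
  $\call^i(N):=\rl{step}_c\cdot\ans^i(N)$.
\item A \emph{bound node} is a pair $N=(n,\nu)$, where
  $\nu=(x_0,\ldots,x_{k-1})$ and $k\le n$.
  Its atom is $\void\mapsto h_0$ if $k=0$, and
  $\{(h_{k-1},x_{k-1})\}\mapsto h_k$ if $k>0$.
  We let $\call^i(N):=w\cdot0$ if $\ask(n,\nu)=\iota_i(w)$.
  Otherwise, $\call^i(N)$ is undefined.
\end{itemize}

\subsubsection*{Events}
Let $i\in\{0,1\}$.
An \emph{$i$-event} is a true statement of one of the following four
forms. It may \emph{produce} an atom.
\begin{enumerate}
\item[(E1)] $\rl{sort}\cdot0$ has tag~$c$.
  This produces $\void\mapsto c$.
\item[(E2)] $\cell_{c,d}(x,y)=\iota_t(w)$ and
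  $\cell_{c^+,d}(x',y)=\iota_{t'}(w')$ for tiles $t,t'$ with
  $(t,t')\notin H^\bullet$, and $\rl{hor}\cdot w\cdot w'$ has tag $0$
  or~$1$.
  Tag~$0$ produces $\{(c,x),(c^+,x')\}\mapsto c^+$, and tag~$1$
  produces $\{(d,y)\}\mapsto d$.
\item[(E3)] $\cell_{c,d}(x,y)=\iota_t(w)$ and
  $\cell_{c,d^+}(x,y')=\iota_{t'}(w')$ for tiles $t,t'$ with
  $(t,t')\notin V^\bullet$, and $\rl{ver}\cdot w\cdot w'$ has tag $0$
  or~$1$.
  Tag~$0$ produces $\{(c,x)\}\mapsto c$, and tag~$1$ produces
  $\{(d,y),(d^+,y')\}\mapsto d^+$.
\item[(E4)] $\call^i(N)$ has tag $0$ or~$1$.
  This event is the \emph{return of~$N$}.
  Tag~$0$ produces $\alpha_N$, and tag~$1$ produces no atom.
\end{enumerate}
The $i$-events form an r.e.\ set, and we fix an enumeration of it,
uniformly in all the data.

\subsubsection*{Answers}
Let $N$ be a node with atom $s\mapsto c$.
On an input~$x$, the program $\ans^i(N)$ scans the $i$-events in
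order.
It stops at the first one to which one of the following cases applies,
giving priority to case~(a):
\begin{enumerate}
\item[(a)] the event is the return of~$N$, with tag~$j$;
  the result is $\iota_{1-j}(0)$;
\item[(b)] it produces an atom ${\le}~(s\cup\{(c,x)\}\mapsto c)$;
  the result is $\iota_0(0)$;
\item[(c)] it produces an atom ${\le}~(\{(c,x)\}\mapsto c^+)$;
  the result is $\iota_1(0)$.
\end{enumerate}

\subsection{Soundness of events}
\label{ss:Sound}
In Sections~\ref{ss:Sound} and~\ref{ss:Tiling}, we fix $i\in\{0,1\}$
and we assume that $z_i\neq\void$, so that $z_{1-i}=\void$.
`Event' means `$i$-event'.

The \emph{active} nodes are the free nodes, and the bound nodes
$(n,\nu)$ such that $\bit(n,\nu)=i$.
Only active nodes can return.
For an active node~$N$ with atom $s\mapsto c$, we let
$$\dom(N)~:=~\begin{cases}
  A_c&\text{if $N$ is free}\\
  \{x\in A_c:\bit(n,\nu x)=i\}&\text{if}~N=(n,\nu).
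\end{cases}$$

\begin{lemma}\label{l:Call}
  Let $N$ be an active node with atom $s\mapsto c$.
  Suppose that $s$ is correct or $b_{c^+}\neq\void$, and that
  $\ans^i(N)\cdot x\in R_c$ for all $x\in\dom(N)$.
  Then $\call^i(N)\in O_c$.
\end{lemma}

\begin{proof}
  For a free node, this is (Step).
  Let $N=(n,\nu)$ be bound, with $\nu=(x_0,\ldots,x_{k-1})$, so that
  $c=h_k$.
  Since $\bit(n,\nu)=i$ is defined, the function $\Arg(n,\nu)$ is
  total.
  Given $x\in A_c$, write $\Arg(n,\nu)\cdot x=\iota_j(w)$.
  \begin{itemize}
  \item If $j=1-i$, then $w\in(\lnot\lnot z_j\to R_c)$ because
    $z_j=\void$.
  \item If $j=i$, then $j$ was obtained as $\bit(n,\nu x)$.
    So $x\in\dom(N)$, and $w\in(\lnot\lnot z_j\to R_c)$ by assumption.
  \end{itemize}
  Hence $\Arg(n,\nu)\in(A_c\to\Diamond R_c)$.
  When $k>0$, we also have
  $\K x_{k-1}\in(\lnot b_{c^+}\to A_{h_{k-1}})$, since $s$ is correct
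  or $b_{c^+}\neq\void$.
  By (First) or (Next), we get $\ask(n,\nu)\in\Diamond O_c$.
  This number has tag~$i$ and $0\in\lnot\lnot z_i$, hence
  $\call^i(N)\in O_c$.
\end{proof}

Two kinds of events are called \emph{final}, and have a \emph{value}:
\begin{itemize}
\item an event that produces an atom $\void\mapsto c$ has the value
  $\iota_c(0)$;
\item the return of a node~$N$ with atom $s\mapsto c$ and with
  $\call^i(N)=\iota_1(u)$ has the value $\iota_{c^+}(u)$.
\end{itemize}

\begin{proposition}\label{p:Sound}
  Every produced atom is true, and the value of every final event
  belongs to~$G$.
\end{proposition}

\begin{proof}
  We prove the first statement by induction along the enumeration of
  events.
  In each case, we assume that the produced atom is false, and we
  derive a contradiction.
  \smallbreak\noindent
  (E1)\quad We have $b_c\neq\void$.
  By (Sort), $\rl{sort}\cdot0\in\bigvee_{c'}\lnot b_{c'}$.
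  Its tag is~$c$, so $b_c=\void$.
  \smallbreak\noindent
  (E2)\quad For tag~$0$, we have $x\in A_c$, $x'\in A_{c^+}$ and
  $b_{c^+}\neq\void$, hence $B_h\neq\void$.
  For tag~$1$, we have $y\in A_d$ and $b_d\neq\void$, hence
  $B_v\neq\void$.
  In both cases, Fact~\ref{f:Cell} gives $w\in p^t_{c,d}$ and
  $w'\in p^{t'}_{c^+,d}$.
  Therefore $\rl{hor}\cdot w\cdot w'\in\lnot b_{c^+}\lor\lnot b_d$, so
  that $b_{c^+}=\void$ for tag~$0$, and $b_d=\void$ for tag~$1$.
  \smallbreak\noindent
  (E3)\quad This is the previous case with the two directions
  exchanged.
  \smallbreak\noindent
  (E4)\quad Here $\call^i(N)$ has tag~$0$, and $\alpha_N=(s\mapsto c)$
  with $s$ correct and $b_c\neq\void$.
  Let $x\in\dom(N)$.
  The computation of $\ans^i(N)\cdot x$ stops at the present event by
  case~(a), unless it stops at an earlier one.
  Case~(b) cannot apply to an earlier event, since the atom
  $s\cup\{(c,x)\}\mapsto c$ is false, whereas all earlier atoms are
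  true.
  So the result is $\iota_1(0)$, which belongs to~$R_c$ because
  $b_{c^+}=\void$.
  By Lemma~\ref{l:Call}, $\call^i(N)\in O_c$.
  Its tag is~$0$, so $b_c=\void$.
  \smallbreak
  We turn to the second statement.
  If $\void\mapsto c$ is produced, then $b_c=\void$, hence
  $\iota_c(0)\in G$.
  Suppose now that $\call^i(N)=\iota_1(u)$, with
  $\alpha_N=(s\mapsto c)$.
  We must show that $u\in(b_{c^+}\to q)$, so we may assume that
  $b_{c^+}\neq\void$.
  For $x\in\dom(N)$, the atom $\{(c,x)\}\mapsto c^+$ is false, so
  case~(c) never applies.
  Hence $\ans^i(N)\cdot x=\iota_0(0)$, which belongs to~$R_c$ because
  $b_c=\void$.
  Lemma~\ref{l:Call} gives $\iota_1(u)\in O_c$, as required.
\end{proof}

\subsection{Recovering a tiling}
\label{ss:Tiling}
We write $\varepsilon$ for the empty sequence.
\begin{proposition}\label{p:Tiling}
  If $\bit(n,\varepsilon)=i$ and no event is final, then $(n,i)$ is
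  possible.
\end{proposition}

\begin{proof}
  All the sets $b_c$ are empty, for otherwise (Sort) would give a
  final event (E1).
  So $\iota_0(0),\iota_1(0)\in R_c$ for all~$c$.
  Say that an atom $s\mapsto c$ is \emph{open} if $s$ is correct and
  no produced atom is ${\le}~(s\mapsto c)$.
  The atoms $\void\mapsto c$ are open, since no event is final.
  \smallbreak\noindent
  \emph{Extending an open atom.}\quad
  Let $N$ be an active node whose atom $s\mapsto c$ is open.
  We claim that there is $x\in\dom(N)$ such that both
  $$s\cup\{(c,x)\}\mapsto c\qquad\text{and}\qquad
  \{(c,x)\}\mapsto c^+$$
  are open.
  Suppose not.
  For each $x\in\dom(N)$, these two sets of codes are correct, so that
  some event falls under case (b) or~(c).
  Hence $\ans^i(N)\cdot x$ is defined, and belongs to~$R_c$.
  By Lemma~\ref{l:Call}, the node~$N$ returns.
  With tag~$0$ this produces $s\mapsto c$, and with tag~$1$ this is a
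  final event.
  Both are excluded.
  \smallbreak\noindent
  \emph{Building the axes.}\quad
  We choose $x_k\in A_{h_k}$ by induction on~$k$.
  Write $s_0:=\void$, $s_{k+1}:=\{(h_k,x_k)\}$ and
  $\nu_k:=(x_0,\ldots,x_{k-1})$.
  We maintain that $s_k\mapsto h_k$ is open, and that
  $\bit(n,\nu_k)=i$ if $k\le n+1$.
  This holds for $k=0$.
  To obtain~$x_k$, we apply the claim to the bound node $(n,\nu_k)$ if
  $k\le n$, and to the free node $s_k\mapsto h_k$ if $k>n$.
  The claim and the definition of $\dom$ preserve the invariant.
  In addition, they show that for all~$k$, the atom
  $$s_k\cup\{(h_k,x_k)\}\mapsto h_k\eqno(*)$$
  is open.
  Using free nodes only, we choose $y_l\in A_{v_l}$ in the same way,
  so that the vertical analogues of the atoms~$(*)$ are open.
  Let $X(k)$ be the tag of~$x_k$.
  Then $X(n)=\bit(n,\nu_{n+1})=i$.
  \smallbreak\noindent
  \emph{Reading the tiles.}\quad
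  By Fact~\ref{f:Cell}, we can write
  $$\cell_{h_k,v_l}(x_k,y_l)=\iota_{\tau(k,l)}(w_{k,l}),\qquad
  \tau(k,l)\in D(h_k,v_l,X(k)),\qquad
  w_{k,l}\in p^{\tau(k,l)}_{h_k,v_l}.$$
  Suppose that $(\tau(k,l),\tau(k+1,l))\notin H^\bullet$.
  By (Hor), there is an event (E2) that produces
  $\{(h_k,x_k),(h_{k+1},x_{k+1})\}\mapsto h_{k+1}$ or
  $\{(v_l,y_l)\}\mapsto v_l$.
  Each of these atoms is below an open atom, which is absurd.
  So $\tau$ respects $H^\bullet$, and similarly it
  respects~$V^\bullet$.
  Since $\tau(0,0)\neq\bullet$, it follows that $\tau$ takes its
  values in~$D$.
  By the definition of the sets $D(c,d,j)$, the pair $(X,\tau)$ is a
  tiling.
\end{proof}

\subsection{Constructing the realizer}
We no longer assume that one of $z_0,z_1$ is nonempty.

\begin{lemma}\label{l:Total}
  If $z_0=z_1=\void$, then $\bit(n,\varepsilon)$ is defined for
  all~$n$.
\end{lemma}

\begin{proof}
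  Here each set $\Diamond C$ consists of all the numbers with tag $0$
  or~$1$.
  We show by downward induction on $k\le n+1$ that $\bit(n,\nu)$ is
  defined for all $\nu\in A_{h_0}\times\cdots\times A_{h_{k-1}}$.
  This is clear for $k=n+1$.
  For $k\le n$, the induction hypothesis shows that
  $\Arg(n,\nu)\cdot x$ is defined for all $x\in A_{h_k}$.
  So $\Arg(n,\nu)\in(A_{h_k}\to\Diamond R_{h_k})$, and (First) or
  (Next) gives $\ask(n,\nu)\in\Diamond O_{h_k}$.
\end{proof}

\begin{proposition}\label{p:Realizable}
  If $\D$ has no computable selector, then $\Phi_{\D}$ is absolutely
  realizable.
\end{proposition}

\begin{proof}
  Consider the program that, given~$r$, runs the following two
  searches in parallel, and acts on the first one that succeeds.
  \begin{enumerate}
  \item Wait until $\rl{side}\cdot0$ returns a number with tag
    $i\in\{0,1\}$.
    Return $\iota_i(0)$.
  \item Using Fact~\ref{f:Impossible}, look for an impossible pair
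    $(n,i)$ such that $\bit(n,\varepsilon)=i$.
    Return $\iota_i(w)$, where $w$ is an index of the function that
    ignores its argument and returns the value of the first final
    $i$-event.
  \end{enumerate}
  Fix any valuation and any $r\in\Theta$.
  We check that the program returns an element of~$\Diamond G$.

  Suppose that $z_0=z_1=\void$.
  By Lemma~\ref{l:Total}, the function $n\mapsto\bit(n,\varepsilon)$
  is total and computable.
  It is not a selector, so search~(2) would succeed, and the program
  terminates.
  Its result has tag $0$ or~$1$, hence belongs to~$\Diamond G$.

  Suppose now that one of $z_0,z_1$ is nonempty.
  Then $\rl{side}\cdot0\in\lnot z_0\lor\lnot z_1$, so that the program
  terminates.
  Let $i$ be the tag of its result.
  If $z_i=\void$, there is nothing to prove.
  If $z_i\neq\void$, the result $\iota_i(w)$ must come from
  search~(2).
  By Proposition~\ref{p:Tiling} there is a final $i$-event, and by
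  Proposition~\ref{p:Sound} we have $w\in(\lnot\lnot z_i\to G)$.
\end{proof}

\section{Refuting the formula}

In Sections~\ref{ss:Valuations}--\ref{ss:Diagonal}, we fix a
computable tiling $(X,\tau)$ of~$\D$, and we use it to show that
$\Phi_{\D}$ is not irrefutable.
The main difficulty is that a realizer of (Step) can test its argument
on only finitely many edges.
We therefore add spare realizers, each of which stands for all
sufficiently distant edges.

\subsection{Defining the valuations}
\label{ss:Valuations}
The \emph{positions} of a sort~$c$ are the elements of
$\Pos(c):=\{k\in\N:c\in\{h_k,v_k\}\}$.
This set is $\{0\}$ if $c$ is initial, and is infinite otherwise.
Distinct sorts of the same direction have no position in common.
The \emph{tokens} of sort~$c$ are the following numbers:
\begin{itemize}
\item for $k\in\Pos(c)$, the \emph{edge} $x=\iota_{X(k)}\<0,k\>$, for
  which we let $|x|:=k$;
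\item if $c$ is not initial, the \emph{spare tokens}
  $x=\iota_0\<1,e\>$ and $x=\iota_0\<2,e\>$ ($e\in\N$), for which we
  let $|x|:=\infty$. By convention, $\infty+1=\infty$.
\end{itemize}
Each spare token~$x$ has a \emph{delay}
$\delta(x)\in\N\cup\{\infty\}$:
\begin{itemize}
\item If $x=\iota_0\<1,e\>$, and $e\cdot x$ has tag $0$ or~$1$, then
  $\delta(x)$ is the running time of this computation.
\item If $x=\iota_0\<2,e\>$, if $e\cdot x=\iota_j(w)$ with
  $j\in\{0,1\}$, and if $w\cdot0$ has tag $0$ or~$1$, then $\delta(x)$
  is the total running time of these two computations.
\item In all other cases, $\delta(x):=\infty$.
\end{itemize}
The relation $\delta(x)\le M$ is decidable.
Given a horizontal token~$x$ and a vertical token~$y$, we let
$t(x,y):=\tau(|x|,|y|)$ if both are edges, and $t(x,y):=\bullet$
otherwise.

Let $m\in\N$.
If $m\cdot0\in\{0,1\}$, this number is the \emph{side} of~$m$.
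If $m$ has a side and $m\cdot1$ is a sort, we call it the \emph{sort}
$c_m$ of~$m$.
In that case, we let $k_m:=m\cdot2$ if $m\cdot2\in\Pos(c_m)$, and
$k_m:=\min\Pos(c_m)$ otherwise.
The side and the sort are partial computable functions of~$m$.

We say which tokens~$x$ of sort~$c$ are \emph{valid} (for~$m$):
\begin{itemize}
\item If $m$ has no sort: all the edges, and the spare tokens with
  $\delta(x)=\infty$.
\item If $c_m$ has the same direction as~$c$: the edges with
  $k_m\in\{|x|,|x|+1\}$, and the spare tokens with $\delta(x)<k_m$.
\item If $c_m$ has the other direction: all the tokens.
\end{itemize}
The valuation $\rho_m$ is now defined as follows:
\begin{itemize}
\item $z_i$ is $\{0\}$ if $m$ has side~$i$, and is empty otherwise;
\item $b_c$ is $\{0\}$ if $m$ has sort~$c$, and is empty otherwise;
\item $q$ is $\Pos(c_m)\setminus\{k_m\}$ if $m$ has a sort, and is
  empty otherwise;
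\item $a^j_c$ is the set of all~$u$ such that $\iota_j(u)$ is a valid
  token of sort~$c$, so that $A_c$ is the set of valid tokens of
  sort~$c$;
\item $p^t_{c,d}$ consists of the numbers $\iota_0\<x,y\>$ with
  $x\in A_c$, $y\in A_d$ and $t(x,y)=t$, together with $\iota_1(0)$ if
  $m$ has a sort.
\end{itemize}
These valuations satisfy the assumption of Lemma~\ref{l:Criterion}.

If $x$ is an edge of sort~$c$, we let $\End(x):=|x|+1$.
If $x$ is a spare token of sort~$c$ with finite delay, we let
$\End(x)$ be the least position of~$c^+$ that exceeds $\delta(x)$.

\begin{fact}\label{f:End}
  Let $x$ be as above, and let $y$ be a number with tag~$1$ such that
  $y\in R_c$ if $x$ is valid.
  Then $\iota_1(\K\,\End(x))\in O_c$.
\end{fact}

\begin{proof}
  Since $\End(x)\in\Pos(c^+)$, the conclusion can fail only if
  $c_m=c^+$ and $k_m=\End(x)$.
  But then $x$ is valid, so $y\in R_c$ and $b_{c^+}=\void$, which is
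  absurd.
\end{proof}

\subsection{Realizing the hypotheses}

\begin{proposition}\label{p:Hypotheses}
  There is a total computable function~$r$ such that
  $r(m)\in\rho_m(\Theta)$ for all~$m$.
\end{proposition}

\begin{proof}
  We describe a realizer of each hypothesis, uniformly in~$m$.
  The formulas (Excl) are realized by~$0$.
  For (Side) and (Sort), we compute the side or the sort of~$m$, and
  we return a number tagged with a different one.

  Let $C$ be the conclusion of an instance of (Step), (Tile), (Hor) or
  (Ver).
  An element of~$C$ can be computed from~$c_m$, when it exists.
  For (Tile), we take $\iota_t(\iota_1(0))$ with any
  $t\in D(c,d,j)$.
  In the other cases, the two disjuncts of~$C$ are implications whose
  premises are distinct variables $b_c$, and we select one whose
  premise is empty.
  Call a procedure \emph{adequate for~$C$} if:
  \begin{enumerate}
  \item[(i)] it terminates when $m$ has no sort;
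  \item[(ii)] its result, whenever there is one, belongs to~$C$.
  \end{enumerate}
  By running an adequate procedure in parallel with the computation
  of~$c_m$, we always obtain an element of~$C$.
  So for these four hypotheses it suffices to give an adequate
  procedure.
  \smallbreak\noindent
  \emph{Hypothesis} (Step).\quad
  Let $e\in(A_c\to R_c)$.
  If $c$ is initial, let $P$ consist of the edge with $|x|=0$.
  Otherwise let $x_e:=\iota_0\<1,e\>$, wait until $\delta(x_e)$ is
  known, and let $P$ consist of~$x_e$ and of the edges~$x$ of sort~$c$
  with $|x|\le\delta(x_e)$.
  Compute $e\cdot x$ for all $x\in P$.
  If one of these values has tag~$1$, return $\iota_1(\K\,\End(x))$
  for the corresponding~$x$.
  Otherwise return $\iota_0(0)$.

  (i)~Suppose that $m$ has no sort.
  If $\delta(x_e)$ were infinite, then $x_e$ would be valid, so
  $e\cdot x_e\in R_c$, and $\delta(x_e)$ would be finite.
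  So it is finite.
  All edges are valid, hence all the computations terminate.

  (ii)~The first kind of result is covered by Fact~\ref{f:End}.
  The result $\iota_0(0)$ could be wrong only if $c_m=c$.
  In that case $P$ contains a valid token~$x$: either the edge with
  $|x|=k_m$, or else~$x_e$.
  Then $e\cdot x\in R_c$ has tag~$1$, so that $\iota_0(0)$ is not
  returned.
  \smallbreak\noindent
  \emph{Hypothesis} (Tile).\quad
  Let $u\in(\lnot B_v\to a^j_c)$ and $u'\in(\lnot B_h\to A_d)$.
  Compute $x:=\iota_j(u\cdot0)$ and $y:=u'\cdot0$, and diverge unless
  they are tokens of sorts $c$ and~$d$.
  Return $\iota_t(\iota_0\<x,y\>)$, where $t:=t(x,y)$.

  Condition~(i) is clear.
  For~(ii), if $m$ has a vertical sort, then every token of sort~$c$
  is valid; otherwise $0\in\lnot B_v$.
  So $x$ is valid in both cases, and so is~$y$ by symmetry.
  If $x$ and $y$ are edges, then $j=X(|x|)$, and $t\in D(c,d,j)$
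  because $(X,\tau)$ is a tiling.
  Otherwise, one of $c,d$ is not initial, and
  $t=\bullet\in D(c,d,j)$.
  \smallbreak\noindent
  \emph{Hypotheses} (Hor) \emph{and} (Ver).\quad
  We treat (Hor), the other case being symmetric.
  Diverge unless the two arguments have the form $\iota_0\<x,y\>$ and
  $\iota_0\<x',y'\>$.
  Then the four tokens are valid, and
  $(t(x,y),t(x',y'))\notin H^\bullet$.
  It follows that
  $$|x'|\neq|x|+1\qquad\text{or}\qquad|y|\neq|y'|.$$
  Compute a number~$M$ that exceeds all the finite values among
  $|x|,|x'|,|y|,|y'|$.
  Diverge if one of the four tokens is spare and has delay ${\le}~M$.
  Otherwise, return $\iota_0(0)$ if $|x'|\neq|x|+1$, and $\iota_1(0)$
  if not.

  (i)~If $m$ has no sort, then the arguments have the required form,
  and valid spare tokens have infinite delay.

  (ii)~Suppose that there is a result, and that $m$ has a sort.
  Consider the two tokens that have the direction of~$c_m$.
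  If one of them is an edge, then $k_m\le M$.
  If one of them is spare, then $k_m>M$.
  So they are both edges or both spare.
  If $c_m=c^+$, we get $|x|+1=k_m=|x'|$ or $|x|=|x'|=\infty$, so that
  the result is $\iota_1(0)$.
  If $c_m=d$, we get $|y|=k_m=|y'|$ or $|y|=|y'|=\infty$, so that the
  result is $\iota_0(0)$.
  In both cases it belongs to $\lnot b_{c^+}\lor\lnot b_d$.
  In all other cases, either result does.
  \smallbreak\noindent
  \emph{Hypotheses} (First) \emph{and} (Next).\quad
  We rename the sorts so that the conclusion is $\Diamond O_c$.
  We are given $e\in(A_c\to\Diamond R_c)$.
  For (Next), we are also given $u\in(\lnot b_{c^+}\to A_{c'})$, where
  $(c')^+=c$.
  If $m$ has side~$i$, then $\iota_{1-i}(0)\in\Diamond O_c$.
  Running the computation of the side in parallel, it thus suffices to
  give a procedure that terminates when $m$ has no side, and whose
  result, if any, belongs to $\Diamond O_c$.

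  We first choose a token~$x$ of sort~$c$.
  For (First), it is the edge with $|x|=0$.
  For (Next), we compute $x':=u\cdot0$, and we diverge unless $x'$ is
  a token of sort~$c'$.
  If $x'$ is an edge, then $x$ is the edge with $|x|=|x'|+1$.
  If $x'$ is spare, then $x:=\iota_0\<2,e\>$.
  Next, we compute $e\cdot x$, and we diverge unless it has the form
  $\iota_j(w)$ with $j\in\{0,1\}$.
  These steps terminate when $m$ has no side, and hence no sort.
  Indeed, $x'$ is then a valid token, and if $e\cdot x$ did not have
  the required form, then $x$ would be an edge or have infinite delay.
  It would thus be valid, contradicting
  $e\in(A_c\to\Diamond R_c)$.

  We return $\iota_j(w')$, where $w'$ ignores its argument and runs
  the following procedure in parallel with the computation of~$c_m$,
  as above.
  Compute $w\cdot0$.
  \begin{itemize}
  \item If it has tag~$1$, return $\iota_1(\K\,\End(x))$.
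  \item If it has tag~$0$, return $\iota_0(0)$, unless $x$ is spare
    and $\delta(x')<\delta(x)$.
  \item In all other cases, diverge.
  \end{itemize}
  (When $x$ is spare and the tag is $0$ or~$1$, the delay $\delta(x)$
  is finite and known, so this is effective.)
  It remains to prove that this procedure is adequate for~$O_c$ when
  $m$ has side~$j$.
  Note that $w\cdot0\in R_c$ then holds whenever $x$ is valid.

  (i)~Suppose that $m$ has no sort.
  If $w\cdot0$ did not have tag $0$ or~$1$, then $x$ would be an edge
  or have infinite delay, and would be valid, which is absurd.
  Moreover, if $x$ is spare, then $x'$ is spare and valid, so that
  $\delta(x')=\infty$.

  (ii)~The first kind of result is covered by Fact~\ref{f:End}.
  Suppose that $\iota_0(0)$ is returned although $c_m=c$.
  We show that $x$ is valid.
  For (First), this holds because $k_m=0$.
  For (Next), we have $0\in\lnot b_{c^+}$, so $x'$ is valid.
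  If $x'$ is an edge, then $k_m=|x'|+1=|x|$, since
  $|x'|\notin\Pos(c)$.
  If $x'$ is spare, then $\delta(x)\le\delta(x')<k_m$.
  Hence $w\cdot0\in R_c$.
  Its tag is~$0$, so $b_c=\void$, which is absurd.
\end{proof}

\subsection{Constructing the counterexample}
\label{ss:Diagonal}

\begin{proposition}\label{p:Refutable}
  If $\D$ has a computable tiling, then $\Phi_{\D}$ is not
  irrefutable.
\end{proposition}

\begin{proof}
  Otherwise, Lemma~\ref{l:Criterion} and
  Proposition~\ref{p:Hypotheses} give a total computable function
  $F(m):=f(m)\cdot r(m)$ such that $F(m)\in\rho_m(\Diamond G)$ for
  all~$m$.
  By the recursion theorem, there is a number~$m$ such that, writing
  $F(m)=\iota_i(w)$:
  \begin{itemize}
  \item $m\cdot0=i$;
  \item if $w\cdot0=\iota_c(w')$, then $m\cdot1=c$, and $m\cdot2$
    computes $w'\cdot0$.
  \end{itemize}
  We evaluate in~$\rho_m$.
  Since $F(m)\in\Diamond G$, the number~$m$ has side~$i$, and so
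  $w\cdot0\in G$.
  Thus $w\cdot0=\iota_c(w')$ for some sort~$c$ and some
  $w'\in(b_c\to q)$.
  Then $m$ has sort~$c$, so that
  $$m\cdot2~=~w'\cdot0~\in~q~=~\Pos(c)\setminus\{k_m\}.$$
  But $m\cdot2\in\Pos(c)$ implies $k_m=m\cdot2$, a contradiction.
\end{proof}

\subsection{Concluding the proof}
\label{ss:Conclusion}
Let $L$ be as in Theorem~\ref{th:Main}.
By Propositions~\ref{p:Dominoes}, \ref{p:Realizable}
and~\ref{p:Refutable}, we have
$$\Phi_{\D_e}\in L\qquad\text{iff}\qquad W_e~\text{is not cofinite}
\eqno(\text{for all}~e\in\N)$$
The set $\{e:W_e~\text{is cofinite}\}$ is $\Sigma^0_3$-complete under
many-one reducibility~\cite[\S IV.3]{Soa87}.
This proves Theorem~\ref{th:Main}.

\subsection{The case of the usual realizability logics}
Theorem~\ref{th:Main} rules out the two usual ways of presenting a
propositional logic:
\begin{corollary}
  Let $L$ be the set of absolutely realizable, of uniformly
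  realizable, of effectively realizable, or of irrefutable formulas.
  Then $L$ is undecidable, and:
  \begin{enumerate}
  \item $L$ is not the set of theorems of any calculus with an r.e.\
    set of axioms and finitary rules; in particular, $L$ is not
    finitely axiomatizable;
  \item $L$ is not the logic of any r.e.\ class of finite Kripke
    frames.
  \end{enumerate}
\end{corollary}

\begin{proof}
  The theorems of such a calculus form an r.e.\ set, and so do the
  formulas refuted in such a class of frames.
\end{proof}

\begin{remark}
  The absolutely realizable formulas are also those that hold
  internally for all truth values of the effective topos, so that the
  corollary applies to the propositional logic of this topos.
  Theorem~\ref{th:Main} gives only a lower bound.
  We do not know whether the four logics above are arithmetical, nor
  whether they coincide.
\end{remark}

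\begin{thebibliography}{99}

\bibitem{AK26}
R.~N. Almeida and S.~B. Knudstorp.
\newblock Medvedev logic is undecidable.
\newblock Preprint, 2026. (Cited from memory; not used in the proofs.)

\bibitem{HJP80}
J.~M.~E. Hyland, P.~T. Johnstone, and A.~M. Pitts.
\newblock Tripos theory.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 88:205--232, 1980.

\bibitem{Kle45}
S.~C. Kleene.
\newblock On the interpretation of intuitionistic number theory.
\newblock {\em J. Symbolic Logic}, 10:109--124, 1945.

\bibitem{KLS59}
G.~Kreisel, D.~Lacombe, and J.~R. Shoenfield.
\newblock Partial recursive functionals and effective operations.
\newblock In {\em Constructivity in Mathematics}, pages 290--297.
  North-Holland, 1959.

\bibitem{Miq20a}
A.~Miquel.
\newblock Implicative algebras: a new foundation for realizability and
  forcing.
\newblock {\em Math. Struct. Comput. Sci.}, 30(5):458--510, 2020.

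\bibitem{Miq20b}
A.~Miquel.
\newblock Implicative algebras II: completeness w.r.t.\ Set-based
  triposes.
\newblock arXiv:2011.09085, 2020.

\bibitem{Nel47}
D.~Nelson.
\newblock Recursive functions and intuitionistic number theory.
\newblock {\em Trans. Amer. Math. Soc.}, 61:307--368, 1947.

\bibitem{Pli77}
V.~E. Plisko.
\newblock The nonarithmeticity of the class of realizable predicate
  formulas.
\newblock {\em Math. USSR Izv.}, 11:453--471, 1977.

\bibitem{Pli09}
V.~Plisko.
\newblock A survey of propositional realizability logic.
\newblock {\em Bull. Symbolic Logic}, 15(1):1--42, 2009.

\bibitem{Ros53}
G.~F. Rose.
\newblock Propositional calculus and realizability.
\newblock {\em Trans. Amer. Math. Soc.}, 75:1--19, 1953.

\bibitem{Soa87}
R.~I. Soare.
\newblock {\em Recursively Enumerable Sets and Degrees}.
\newblock Springer, 1987.

\bibitem{Tro73}
A.~S. Troelstra, editor.
\newblock {\em Metamathematical Investigation of Intuitionistic
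  Arithmetic and Analysis}.
\newblock Lecture Notes in Mathematics 344. Springer, 1973.

\bibitem{Wan61}
H.~Wang.
\newblock Proving theorems by pattern recognition II.
\newblock {\em Bell System Tech. J.}, 40:1--41, 1961.

\end{thebibliography}

\end{document}
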